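\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\HH{\mathcal H}
\def\G{\mathcal G}
\def\V{\mathcal V}
\def\X{\mathcal X}
\def\N{\mathcal N}
\def\K{\mathcal K}
\def\D{\mathcal D}
\def\B{\mathcal B}
\def\CC{\mathcal C}
\def\d{\mathrm d}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Spectral and scattering theory for steady Euler flows:\\
linear inviscid damping without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

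\begin{abstract}
We study the two-dimensional Euler equation linearized at a steady flow which need not be a shear flow or a circular vortex, and which may have hyperbolic stagnation points. The vorticity of the flow is a function of its stream function, with non-vanishing derivative. The stream function is a Morse function, subject to a mild condition which always holds in the analytic case. We prove that there is no singular continuous spectrum and that the wave operators exist and are complete. Consequently, every square integrable vorticity perturbation of an Arnold stable flow is the sum of eigenmodes and of a solution whose velocity tends to zero. Without stability, the same holds up to finitely many dimensions.
\end{abstract}

\section{Introduction}\label{sec_intro}

Consider a steady flow of an ideal fluid in two dimensions, and a small disturbance of its vorticity. If the disturbance were merely carried by the flow, it would be stretched into ever thinner filaments, and the velocity field it generates would tend to zero. In the linearized Euler equation, the disturbance also acts on itself through the Biot--Savart law. The persistence of the decay in spite of this non-local feedback is called linear inviscid damping. It is well understood for shear flows and for circular vortices, because a Fourier transform then reduces the problem to a family of ordinary differential equations.

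Most steady flows have no continuous symmetry. Their Fourier modes along the streamlines are all coupled, and the streamlines may be separated by separatrices, on which the period is infinite. To the best of our knowledge, damping has remained an open problem for this general class, even for flows which are stable in the sense of Arnold: the velocity was only known to decay in time average. We solve this problem under the assumptions described in the abstract.

Two examples show what kind of statement is obtained. We write $\psi$ for the stream function of the steady flow, $\Phi_t$ for its flow map, and $\omega(t)$ for a solution of the linearized vorticity equation. We say that $\omega$ \emph{scatters up to eigenmodes} if
\begin{equation}\label{eq_resolution}
\omega(t)=\sum_k e^{-i\lambda_k t}\omega_k+\omega_\pm\circ\Phi_{-t}+o(1)
\quad\text{in }L^2\text{ as }t\to\pm\infty,
\end{equation}
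where each term $e^{-i\lambda_kt}\omega_k$ is a solution with $\lambda_k\in\R$, the series converges uniformly in $t$, and the velocity generated by $\omega_\pm\circ\Phi_{-t}$ tends to $0$ in $L^2$.

\begin{Example}[Cellular flow]\label{ex_cell}
Let $\psi=\sin x\sin y$ in the square $[0,\pi]^2$. Every solution with $\omega(0)\in L^2$ scatters up to eigenmodes, and the frequencies $\lambda_k$ can only accumulate at integers.
\end{Example}

\begin{Example}[Arnold stable flows]\label{ex_Arnold}
Let $M$ be a compact, simply connected planar domain with analytic boundary, and let $\mu_1$ be its first Dirichlet eigenvalue. Let $\psi$ be a smooth solution of $\Delta\psi=F(\psi)$ vanishing on $\partial M$, where $F$ is analytic and either $F'>0$ or $-\mu_1<F'<0$. Suppose that the critical points of $\psi$ are interior and non-degenerate. Then every solution with $\omega(0)\in L^2$ scatters up to eigenmodes, and the frequencies $\lambda_k$ can only accumulate on a discrete set.
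\end{Example}

Our method comes from the work of Richard and Tsuzu \cite{RT} on topological crystals perturbed by infinitely many new edges, which builds on \cite{GN,PR}. There, the unperturbed operator is fibered, and its conjugate operator is a first order operator in the base variable. The new edges produce a highly non-local perturbation. It is nevertheless harmless for scattering, because it maps the Sobolev space of order $-s$ into the one of order $s$ for some $s>1/2$. We apply this principle to the transport operator, which is fibered over the set of streamlines. The Biot--Savart law, which links every mode on every streamline to all the others, takes the place of the new edges.

Three difficulties appear in this transfer. First, infinitely many bands cross each non-zero frequency near a separatrix, and the conjugate operator has to be controlled on all of them at once. We show that this costs only logarithms. Second, the perturbation gains exactly one derivative, which is not enough. We factor the transport operator out of it, and the remaining factor gains two. Third, the linearized operator is not self-adjoint in general. We therefore replace Mourre's theorem by the Fredholm argument of Agmon \cite{Ag}, and use the conserved energy as an indefinite scalar product.

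Let us compare with earlier work. The linearization at a monotone shear flow was treated as a Friedrichs model by Faddeev \cite{Fa}. Damping, with rates, has been proved for shear flows in \cite{WZZ1,WZZ2,IIJ} and for circular vortices in \cite{BCV,IJ}. A conjugate operator was used for shear flows by Grenier, Nguyen, Rousset and Soffer \cite{GNRS}. All these papers rely on the symmetry of the flow.

The closest approach which does not need a symmetry is that of Lin and Xu \cite{LX}, based on the Hamiltonian theory of Lin and Zeng \cite{LZ}. We take from them the use of the conserved energy. Their RAGE theorem gives decay in time average on the continuous subspace. It does not exclude singular continuous spectrum, and it yields neither the decay of the velocity as $t\to\infty$ nor an asymptotic profile for the vorticity. Action-angle variables near separatrices have been used for passive scalars in \cite{BCM}, and for one-dimensional Vlasov equations in \cite{De,FHR}.

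Section \ref{sec_main} contains the framework and the statements. The transport operator is analysed in Section \ref{sec_free}, and the theorems and the examples are proved in Section \ref{sec_proof}.

We end with a comment on the scope of the results. Our quantitative estimates are integrated in time, and we do not prove pointwise rates for smooth data. Nor do we exclude oscillating eigenmodes in general. We do give a criterion for their absence, and it applies to flows with separatrices.

\begin{Example}[Cat's eyes]\label{ex_eye}
On the cylinder $(\R/2\pi\Z)\times\R$, the function
$$
\psi=\varepsilon^{-1}\big(\cosh(\sqrt\varepsilon\,y)-1\big)+\delta\cos x\,\cosh(\sqrt{1+\varepsilon}\,y)
$$
solves $\Delta\psi=1+\varepsilon\psi$. Let $M$ be the component of $\{\psi\le2\delta\}$ containing $\{y=0\}$. If $\delta>0$ is small and $0<\varepsilon<\varepsilon_0(\delta)$, then the velocity of every solution with $\omega(0)\in L^2(M)$ converges in $L^2$, as $t\to\pm\infty$, to that of a stationary solution.
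\end{Example}

\section{Framework and main result}\label{sec_main}

We successively introduce the linearized operator, the geometry of the streamlines, and the subspaces on which the results are stated.

\subsection{The linearized Euler equation}

Let $M$ be a flat torus, a round sphere, or a compact connected domain with smooth boundary in the plane or in a flat cylinder. For $s\ge0$, let $\G^s$ be the Sobolev space of order $s$ on $M$, and let $\G^{-s}$ be its dual.

If $\partial M=\emptyset$, let $\V\subset\G^1$ consist of the functions with mean zero. Otherwise, let $\V$ consist of the functions which vanish on one fixed boundary component and are constant on each of the others. We endow $\V$ with the norm $\|\nabla\varphi\|_{L^2}$. For a vorticity $\omega$, we define $G\omega\in\V$ and the velocity $v$ by
$$
\int_M\nabla G\omega\cdot\nabla\overline\varphi=\int_M\omega\,\overline\varphi\quad\forall\varphi\in\V,
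\qquad v:=-\nabla^\perp G\omega .
$$
This sets the conserved circulations, or the mean velocity, of the perturbation equal to zero. One has $\|v\|_{L^2}=\|\omega\|_{\V^*}$. The operator $G$ is symmetric and non-negative. It maps $\G^{-1}$ to $\G^1$, and $L^2$ to $\G^2$ by elliptic regularity. Interpolation gives
\begin{equation}\label{eq_G}
G\in\B(\G^{-s},\G^{2-s}),\qquad 0\le s\le1 .
\end{equation}

Let $\psi\in C^\infty(M;\R)$ be locally constant on $\partial M$, set $u:=\nabla^\perp\psi$, and let $\Phi_t$ be the flow of $u$. If $\Delta\psi=F(\psi)$, then $u$ is a steady Euler flow, and the linearized vorticity equation reads
\begin{equation}\label{eq_Euler}
\partial_t\omega+u\cdot\nabla(\omega+qG\omega)=0
\end{equation}
with $q=F'(\psi)$. We study \eqref{eq_Euler} for any smooth real function $q$ which satisfies $u\cdot\nabla q=0$ and vanishes nowhere.

In the Hilbert space $\HH:=L^2(M,|q|^{-1}\d x)$, let $H_0:=-iu\cdot\nabla$ be the self-adjoint generator of $e^{-itH_0}\omega=\omega\circ\Phi_{-t}$. We set
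$$
V:=qG,\qquad H:=H_0(1+V),\qquad Q(\omega,\omega'):=\<(1+V)\omega,\omega'\>,
$$
and $Q(\omega):=Q(\omega,\omega)$. The operator $V$ is compact and self-adjoint, and $H_0V$ is compact by \eqref{eq_G}. Hence $H$, with domain $\D(H_0)$, generates a strongly continuous group $U(t)=e^{-itH}$ which solves \eqref{eq_Euler}. Since $H$ is symmetric for $Q$, this group preserves $Q$, which is Arnold's energy-Casimir form.

Let $\kappa<\infty$ be the number of non-positive eigenvalues of $1+V$, counted with multiplicity. Any subspace on which $Q\le0$ has dimension at most $\kappa$. Finally, let $P$ be the orthogonal projection onto $\HH_1:=\overline{\Ran H_0}$. This subspace consists of the vorticities with zero time average along the orbits of $u$, and it is invariant under $U(t)$.

\subsection{Cells and thresholds}

Suppose that the critical points of $\psi$ are interior and non-degenerate, so that each of them is a centre or a saddle. Remove from $M$ the boundary, the centres, and the components of level sets which contain a saddle. The remaining set has full measure and is a finite union of open annuli, called \emph{cells}. A cell is foliated by periodic orbits, labelled by the value $h$ of $\psi$ in an open interval $J$. We write $\Pi(h)$ for the period and $\Omega(h):=2\pi/\Pi(h)$ for the frequency, without indicating the cell.

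An end $h_*$ of $J$ is \emph{regular} if it corresponds to a centre or to a boundary component. The period is the derivative of the area with respect to $h$, up to a sign. By the Morse lemma, it is therefore smooth and positive up to a regular end, and analytic if $\psi$ is. The other ends are \emph{hyperbolic}, and near them
\begin{equation}\label{eq_period}
\Pi(h)=-\alpha(h)\log|h-h_*|+\beta(h),\qquad \alpha(h_*)>0,
\end{equation}
with $\alpha,\beta$ smooth up to $h_*$. Indeed, the isochore Morse lemma \cite{CV} provides area preserving coordinates $(a,b)$ near a saddle in which $\psi=h_*+g(ab)$, with $g$ smooth, $g(0)=0$ and $g'(0)\ne0$. An orbit crosses the box $|a|,|b|\le r$ in the time $|g'(ab)|^{-1}\log(r^2/|ab|)$, and the transit times between such boxes are smooth in $h$.

\begin{Definition}
Let $\CC$ be the set of values taken by $\Omega$, in all the cells, at the regular ends and at the zeros of $\Omega'$. The set of thresholds is $\tau:=\{nc\mid n\in\Z,\ c\in\CC\}$.
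\end{Definition}

By \eqref{eq_period}, $\Omega'$ does not vanish near a hyperbolic end. Thus $\CC$ is a compact subset of $(0,\infty)$, and $\tau$ is closed and contains $0$. If $\psi$ is analytic up to the boundary, then $\CC$ is finite and $\tau$ is discrete.

\subsection{Perturbations of steady flows}

A closed subspace $\X\subset\HH$ is called \emph{admissible} if it is invariant under the group $U$ and if $Q\ge0$ on $\X$. In this case $\N:=\{\omega\in\X\mid Q(\omega)=0\}$ is an invariant subspace of dimension at most $\kappa$. In particular $\N\subset\D(H)$ and $H\N\subset\N$.

Let $p$ be the orthogonal projection of $\HH$ onto $\N^\perp$, and set $\K:=p\X$. Since $V$ is compact, $Q$ is a scalar product on $\K$ equivalent to that of $\HH$. For this scalar product $pU(t)$ is a unitary group on $\K$. We write it as $e^{-itK}$, where $K=pH$ is self-adjoint on $\D(H)\cap\K$. If $Q$ is positive definite, that is for an Arnold stable flow, one can simply take $\X=\K=\HH$ and $K=H$.

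\begin{Theorem}\label{thm_main}
Assume the following conditions:
\begin{enumerate}
\item[(i)] Monotonicity: $q$ is smooth, real, nowhere zero, and $u\cdot\nabla q=0$.
\item[(ii)] Stagnation points: the critical points of $\psi$ are interior and non-degenerate.
\item[(iii)] Frequencies: $\CC$ is countable, as is always the case for analytic $\psi$.
\end{enumerate}
Let $s>1/2$, and let $\Sigma$ be the union of $\tau$ and of the real eigenvalues of $H$. Then:
\begin{enumerate}
\item[1.] The set $\Sigma$ is closed and countable. For $\lambda\in\R\setminus\Sigma$, the limits $(H-\lambda\mp i0)^{-1}$ exist in $\B(\G^s,\G^{-s})$.
\item[2.] There is an admissible subspace of codimension at most $\kappa$.
\end{enumerate}
Moreover, the following assertions hold for every admissible subspace $\X$.
\begin{enumerate}
\item[3.] The operator $K$ has no singular continuous spectrum. If $\N=\{0\}$, its eigenvalues outside $\tau$ have finite multiplicity and can only accumulate on $\tau$.
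\item[4.] The limits
$$
W_\pm\xi:=\lim_{t\to\pm\infty}e^{itH_0}e^{-itK}\xi,\qquad \xi\in\K_{\rm ac}(K),
$$
exist and define isometries from $(\K_{\rm ac}(K),Q)$ into $\HH_{\rm ac}(H_0)$. These are onto if $\X\cap\HH_1$ has finite codimension in $\HH_1$.
\item[5.] If $\N=\{0\}$ and $I\subset\R\setminus\Sigma$ is a compact interval, then
$$
\int_\R\|U(t)E^K(I)\xi\|_{\G^{-s}}^2\,\d t\le C\|\xi\|^2\qquad\forall\xi\in\X .
$$
\end{enumerate}
\end{Theorem}

Let $\omega(0)\in\X$, and decompose $p\omega(0)$ into eigenvectors $\omega_k$ of $K$ and an absolutely continuous part $\xi$. Assertions 3 and 4 give
\begin{equation}\label{eq_res2}
p\,\omega(t)=\sum_ke^{-i\lambda_kt}\omega_k+(W_\pm\xi)\circ\Phi_{-t}+o(1)\qquad\text{as }t\to\pm\infty .
\end{equation}
The second term tends weakly to $0$, since $W_\pm\xi\in\HH_{\rm ac}(H_0)$. The map $\omega\mapsto v$ is compact, so the corresponding velocity tends to $0$ in $L^2$. When $\N=\{0\}$, this is \eqref{eq_resolution}. For a general, possibly unstable, flow, \eqref{eq_res2} holds after imposing at most $\kappa$ linear conditions on the data, and $p$ discards at most $\kappa$ directions.

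Under an additional twist condition, the estimates can be made uniform through the thresholds.

\begin{Theorem}\label{thm_twist}
Assume (ii), and suppose that in every cell $\Omega'$ vanishes nowhere, regular ends included. There is a constant $C_0=C_0(M,\psi)$ with the following property. If $q$ is a constant with $0<q<1/C_0$, then $H$ has no non-zero eigenvalue, and
\begin{equation}\label{eq_global}
\int_\R\|v(t)\|_{L^2}^2\,\d t\le C\|\omega(0)\|_{L^2}^2\qquad\forall\,\omega(0)\in\HH_1 .
\end{equation}
\end{Theorem}

\section{Fibration and conjugate operator}\label{sec_free}

This section concerns the transport operator $H_0$ only. Conditions (i) and (ii) are assumed throughout.

\subsection{The conjugate operator near a separatrix}

In each cell, fix an integral curve $\gamma:J\to M$ of $N:=\nabla\psi/|\nabla\psi|^2$, with $\psi(\gamma(h))=h$. For $\theta\in\R/2\pi\Z$ and $n\in\Z$, set
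$$
X(h,\theta):=\Phi_{\theta/\Omega(h)}(\gamma(h)),\qquad
\varphi_n(h):=\frac1{\sqrt{2\pi}}\int_0^{2\pi}\varphi(X(h,\theta))\,e^{-in\theta}\,\d\theta .
$$
In these coordinates $u=\Omega\,\partial_\theta$, the area element is $\Omega^{-1}\d h\,\d\theta$, and $q$ depends only on $h$. Thus $H_0$ is fibered: it multiplies $\varphi_n$ by the band function $n\Omega(h)$.

Let $J'$ be a component of $\{h\in J\mid\Omega'(h)\neq0\}$. On $J'$ we use the variable $\rho:=\log\Omega(h)$, for which
$$
\partial_\rho=b(h)\,\partial_h\ \text{ with }\ b:=-\frac{\Pi}{\Pi'},\qquad
\frac{\d x}{|q|}=m\,\d\rho\,\d\theta\ \text{ with }\ m:=\frac{|b|}{|q|\,\Omega}.
$$
The bands become $ne^\rho$, so that $[\partial_\rho,H_0]=H_0$. The single vector field $\partial_\rho$ is therefore conjugate to all the bands at once.

Let $\chi\in C^\infty(J';\R)$ be constant near a hyperbolic end, if $J'$ has one, and zero near every other end of $J'$. We define
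\begin{equation}\label{eq_Gamma}
\Gamma:\HH\to L^2\big(\R,\d\rho;\ell^2(\Z)\big),\qquad (\Gamma\varphi)_n:=\chi\,m^{1/2}\varphi_n,
\end{equation}
extended by zero outside $\log\Omega(J')$. The next result says that the conjugate operator costs barely more than one derivative on $M$.

\begin{Proposition}\label{prop_Gamma}
For $k\ge0$, $r\in[0,1]$ and $\epsilon>0$, the map $\varphi\mapsto\Pi^k\Gamma\varphi$ is bounded from $\G^{r+\epsilon}$ to the Sobolev space $\G^r\big(\R;\ell^2(\Z)\big)$.
\end{Proposition}

\begin{proof}
We first estimate $\partial_hX$. The vector field $Z:=\partial_h[\Phi_t(\gamma(h))]$ commutes with $u=\partial_t$ and satisfies $Z\cdot\nabla\psi=1$. Hence $Z=N+a(h,t)u$, where $a(h,0)=0$ and $(\partial_ta)u=-[u,N]$. Since $|u|=|\nabla\psi|$ and
$$
|[u,N]|\le|u||\nabla N|+|N||\nabla u|\le C|\nabla\psi|^{-1},
$$
one has $|\partial_ta|\le C|\nabla\psi|^{-2}$. For $0\le\theta\le2\pi$ one has $\partial_hX=Z+\frac{\theta}{2\pi}\Pi'u$, and therefore
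\begin{equation}\label{eq_dX}
|\partial_hX|\le|\nabla\psi|^{-1}+C\Big(\Pi\max_{\theta'}|\nabla\psi(X(h,\theta'))|^{-2}+|\Pi'|\Big)|\nabla\psi| .
\end{equation}

Near a hyperbolic end, write $d:=|h-h_*|$. The saddles are non-degenerate, so $|\nabla\psi|^2\ge cd$ there. By \eqref{eq_period}, one has $c/d\le|\Pi'|\le C/d$ and $|\Pi''|\le C/d^2$. It follows that
$$
|b|\le Cd\,\Pi,\qquad |b'|\le C\Pi,\qquad|\partial_hX|\le C\Pi/d,\qquad|\partial_hq|\le Cd^{-1/2}.
$$
Since $\partial_\rho\log m=b'-b\,\partial_hq/q-1$, we obtain
$$
|\partial_\rho X|\le C\Pi^2,\qquad|\partial_\rho\log m|\le C\Pi .
$$
These two bounds hold on the rest of the support of $\chi$ by compactness. Moreover $\partial_\rho\Pi=-\Pi$, the function $\partial_\rho\chi$ is bounded, and $\Pi$ is bounded from below. For smooth $\varphi$, the chain rule and Parseval's identity then give
$$
\|\Pi^k\Gamma\varphi\|\le C\|\Pi^k\varphi\|_{L^2(M)},\qquad
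\|\partial_\rho(\Pi^k\Gamma\varphi)\|\le C\big\|\Pi^{k+2}(|\varphi|+|\nabla\varphi|)\big\|_{L^2(M)} .
$$

The integral of $\Pi^\ell$ over a cell equals $\int_J\Pi^{\ell+1}\d h$, which is finite for every $\ell$ by \eqref{eq_period}. On the other hand, $\G^\epsilon$ embeds into $L^{2+\epsilon'}(M)$ for some $\epsilon'>0$. H\"older's inequality yields the statement for $r=0$ and $r=1$, and interpolation gives the other values.
\end{proof}

\subsection{Limiting absorption for the transport operator}

The estimate on a single band is elementary. Its constant is uniform, and this will allow us to sum over the bands.

\begin{Lemma}\label{lem_scalar}
Let $r>1/2$ and $f_1,f_2\in\G^r(\R)$. The function
$$
S(c):=\int_\R\frac{e^\rho}{e^\rho-c}\,f_1(\rho)\overline{f_2(\rho)}\,\d\rho,\qquad c\in\C\setminus\R,
$$
satisfies $|S(c)|\le C_r\|f_1\|_{\G^r}\|f_2\|_{\G^r}$, and extends continuously to $\R\setminus\{0\}$ from each half-plane. If $f_1=f_2=f$, then $\im S(c\pm i0)$ equals $\pm\pi|f(\log c)|^2$ for $c>0$, and $0$ for $c<0$.
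\end{Lemma}

\begin{proof}
The product $f_1\overline{f_2}$ is integrable and H\"older continuous, with both norms bounded by $C\|f_1\|_{\G^r}\|f_2\|_{\G^r}$. After a translation in $\rho$, we may assume that $|c|$ is close to $1$. The kernel is then bounded for $|\rho|\ge1$. We isolate the remaining region with a smooth cutoff and take $e^\rho$ as the variable. This gives the Cauchy integral of a compactly supported H\"older function, to which the Plemelj--Privalov theorem applies.
\end{proof}

For $z\in\C\setminus\R$ we set $R_0(z):=(H_0-z)^{-1}$ and $B(z):=H_0R_0(z)=1+zR_0(z)$.

\begin{Proposition}\label{prop_free}
Let $I\subset\R\setminus\tau$ be a compact interval, and let $1/2<s<1$.
\begin{enumerate}
\item[(a)] In the norm of $\B(\G^s,\G^{-s})$, the functions $B$ and $R_0$ extend continuously to each of the sets $\{\re z\in I,\ \pm\im z\ge0\}$.
\item[(b)] Let $\lambda\in I$ and $\varphi\in\G^{2-s}$. If $\im\<B(\lambda\pm i0)\varphi,\varphi\>=0$, then
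$$
\sup_{\epsilon>0}\|B(\lambda\pm i\epsilon)\varphi\|\le C\|\varphi\|_{\G^{2-s}},
$$
with $C$ independent of $\lambda$ and $\varphi$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The set $\{0\}\cup\{|\lambda|/n\mid\lambda\in I,\ n\ge1\}$ is compact and disjoint from $\CC$. Choose $g\in C^\infty(\R;[0,1])$ equal to $1$ near this set and to $0$ near $\CC$, and put $\chi:=g(\Omega)$ in every cell. The support of $\chi$ meets only finitely many components $J'$, and each of them gives an operator \eqref{eq_Gamma}. Summing over these operators, one has
\begin{equation}\label{eq_B}
\<B(z)\varphi,\varphi'\>=\<(1-\chi^2)B(z)\varphi,\varphi'\>
+\sum_\Gamma\sum_{n\ne0}\int_\R\frac{e^\rho}{e^\rho-z/n}\,(\Gamma\varphi)_n\overline{(\Gamma\varphi')_n}\,\d\rho .
\end{equation}
On the support of $1-\chi^2$, one has $|n\Omega-z|\ge c(1+|n\Omega|)$ for all $n$ and all $z$ with $\re z\in I$. Hence $(1-\chi^2)^{1/2}B(z)$ is bounded and norm continuous in $\B(\HH)$ on this strip.

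(a) Take $1/2<r<s_1<s$. By Lemma \ref{lem_scalar}, the $n$-th integral in \eqref{eq_B} is bounded by $C\|(\Gamma\varphi)_n\|_{\G^r}\|(\Gamma\varphi')_n\|_{\G^r}$. By Proposition \ref{prop_Gamma}, the sum of these bounds is at most $C\|\varphi\|_{\G^{s_1}}\|\varphi'\|_{\G^{s_1}}$. Thus $B(z)$ is bounded in $\B(\G^{s_1},\G^{-s_1})$, and it is weakly continuous up to $I$ by dominated convergence. The embedding $\G^s\subset\G^{s_1}$ is compact, which gives norm continuity in $\B(\G^s,\G^{-s})$. The claim for $R_0(z)=(B(z)-1)/z$ follows because $0\notin I$.

(b) Set $\rho_n:=\log(\lambda/n)$ for $n\lambda>0$. All these $n$ have the same sign, so \eqref{eq_B} and Lemma \ref{lem_scalar} give
$$
\big|\im\<B(\lambda\pm i0)\varphi,\varphi\>\big|=\pi\sum_\Gamma\sum_{n\lambda>0}|(\Gamma\varphi)_n(\rho_n)|^2 .
$$
Hence $(\Gamma\varphi)_n(\rho_n)=0$ for all these $n$. For $\re z=\lambda$, the modulus of $e^\rho/(e^\rho-z/n)$ is at most $1+|\rho-\rho_n|^{-1}$ if $n\lambda>0$, and at most $1$ if $n\lambda<0$. Hardy's inequality therefore gives
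$$
\|\chi B(z)\varphi\|^2=\sum_\Gamma\|\Gamma B(z)\varphi\|^2\le C\sum_\Gamma\|\Gamma\varphi\|_{\G^1(\R;\ell^2)}^2 .
$$
Since $2-s>1$, Proposition \ref{prop_Gamma} concludes the proof.
\end{proof}

We shall combine this with Kato's theory of smooth operators \cite[Thms.~XIII.25 and XIII.30]{RS}. If $j$ is a bounded operator from $\HH$ to a Hilbert space, and if $jR_0(z)j^*$ is uniformly bounded for non-real $z$ with $\re z$ in an interval $I$, then $\int_\R\|je^{-itH_0}E^{H_0}(I)\eta\|^2\d t\le C\|\eta\|^2$. For $I$ and $s$ as in Proposition \ref{prop_free}, it follows that $H_0$ has no eigenvalue in $I$ and that
\begin{equation}\label{eq_Kato}
\int_\R\|e^{-itH_0}E^{H_0}(I)\eta\|^2_{\G^{-s}}\,\d t
+\sup_{\epsilon>0}\int_I\|R_0(\lambda\pm i\epsilon)\eta\|_{\G^{-s}}^2\,\d\lambda\le C\|\eta\|^2 .
\end{equation}
The second bound follows from the first one, applied to a slightly larger interval, and from Plancherel's theorem.

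\section{Proof of the main result}\label{sec_proof}

It suffices to consider $1/2<s<1$. By \eqref{eq_G}, the non-local operator $V$ is then compact from $\G^{-s}$ to $\G^s$. This is the counterpart of the condition imposed in \cite{RT} on the new edges. It enters through the factorization
\begin{equation}\label{eq_factor}
H-z=(H_0-z)\big(1+B(z)V\big),\qquad z\in\C\setminus\R .
\end{equation}

\begin{Lemma}\label{lem_kernel}
Let $I\subset\R\setminus\tau$ be a compact interval and $\lambda\in I$. The kernel of $1+B(\lambda\pm i0)V$ in $\G^{-s}$ equals $\ker(H-\lambda)$, and its elements satisfy
\begin{equation}\label{eq_apriori}
\|\omega\|\le C\|\omega\|_{\G^{-s}},
\end{equation}
with $C$ independent of $\lambda\in I$.
\end{Lemma}

\begin{proof}
Let $z=\lambda\pm i\epsilon$. Suppose that $\omega\in\G^{-s}$ and $\omega=-B(\lambda\pm i0)\varphi$, where $\varphi:=V\omega\in\G^{2-s}$. The number $\<\omega,V\omega\>$ is real, so Proposition \ref{prop_free}(b) applies. It shows that $-B(z)\varphi$ is bounded in $\HH$, and therefore converges weakly in $\HH$ to $\omega$ as $\epsilon\to0$. It also gives \eqref{eq_apriori}. Passing to the limit in $(H_0-z)B(z)\varphi=H_0\varphi$, we find that $\omega\in\D(H_0)$ and $H\omega=\lambda\omega$.

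Conversely, if $H\omega=\lambda\omega$, then \eqref{eq_factor} gives $(1+B(z)V)\omega=\mp i\epsilon R_0(z)\omega$. The right-hand side tends to $0$, because $\lambda$ is not an eigenvalue of $H_0$.
\end{proof}

\begin{Proposition}\label{prop_LAP}
Assertion 1 of Theorem \ref{thm_main} holds, and so does the statement on eigenvalues in assertion 3. Moreover, for each compact interval $I\subset\R\setminus\Sigma$ there is $\epsilon_0>0$ such that
\begin{equation}\label{eq_L2}
\sup_{0<\epsilon<\epsilon_0}\int_I\|(H-\lambda\mp i\epsilon)^{-1}\omega\|^2_{\G^{-s}}\,\d\lambda\le C\|\omega\|^2\qquad\forall\omega\in\HH .
\end{equation}
\end{Proposition}

\begin{proof}
The embedding $\HH\subset\G^{-s}$ is compact. By \eqref{eq_apriori}, the eigenspaces for real eigenvalues outside $\tau$ are thus finite dimensional.

Let distinct real eigenvalues $\lambda_k$ converge to $\lambda\notin\tau$, with normalized eigenvectors $\omega_k$. Along a subsequence, $\omega_k$ converges to some $\omega$, weakly in $\HH$ and strongly in $\G^{-s}$. Then $H\omega=\lambda\omega$, and $\omega\ne0$ by \eqref{eq_apriori}. One has $Q(\omega_k,\omega_l)=0$ for $k\ne l$. Letting $k\to\infty$ and then $l\to\infty$, we get $Q(\omega)=0$.

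This is impossible if all $\omega_k$ belong to an admissible subspace with $\N=\{0\}$. In general it can occur for at most $\kappa$ values of $\lambda$, since the corresponding vectors $\omega$ are linearly independent and $Q$ vanishes on their span. As $\tau$ is closed and countable, so is $\Sigma$.

Now let $I\subset\R\setminus\Sigma$. The operator $B(z)V$ is compact in $\G^{-s}$ and norm continuous up to $I$. By Lemma \ref{lem_kernel} and the Fredholm alternative, $1+B(z)V$ has a norm continuous inverse for $\re z\in I$ and $0\le\pm\im z\le\epsilon_0$. For non-real $z$ in this set, it is also invertible in $\HH$, and \eqref{eq_factor} gives
$$
(H-z)^{-1}=\big(1+B(z)V\big)^{-1}R_0(z).
$$
The remaining claims follow from Proposition \ref{prop_free}(a) and from \eqref{eq_Kato}.
\end{proof}

We next fix an admissible subspace $\X$ and transfer \eqref{eq_L2} to the self-adjoint operator $K$.

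\begin{Proposition}\label{prop_lift}
Let $I\subset\R\setminus\Sigma$ be a compact interval and $\K_I:=E^K(I)\K$. There is a bounded operator $L:\K_I\to\X\cap\D(H)$ such that $pL=1$, $HL=LK$ and
\begin{equation}\label{eq_smooth}
\int_\R\|Le^{-itK}\xi\|^2_{\G^{-s}}\,\d t\le C\|\xi\|^2\qquad\forall\xi\in\K_I .
\end{equation}
In addition, $\K_I\subset\K_{\rm ac}(K)$.
\end{Proposition}

\begin{proof}
Let $D$ be the characteristic polynomial of $H|_\N$, with $D=1$ if $\N=\{0\}$. Its roots are eigenvalues of $H$, so it does not vanish on $I$. The space $\K_I\oplus\N$ is contained in $\D(H)$ and is invariant under $H$, because $H\xi-K\xi\in\N$ for $\xi\in\K_I$. On this space $H$ is bounded, by the closed graph theorem. We set $L:=D(H)D(K)^{-1}$ on $\K_I$. Then $pL=1$, and $HL=LK$ because $D(H)$ vanishes on $\N$.

Let $I'\subset\R\setminus\Sigma$ be a compact interval containing $I$ in its interior. By Plancherel's theorem,
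$$
2\pi\int_0^\infty e^{-2\epsilon t}\|Le^{\mp itK}\xi\|^2_{\G^{-s}}\,\d t=\int_\R\|L(K-\lambda\mp i\epsilon)^{-1}\xi\|^2_{\G^{-s}}\,\d\lambda .
$$
The integral over $\R\setminus I'$ is at most $C\|\xi\|^2$ by the spectral theorem. On $I'$ we use $L(K-z)^{-1}=(H-z)^{-1}L$ and \eqref{eq_L2}. Letting $\epsilon\to0$ gives \eqref{eq_smooth}.

Finally, let $\xi\in\K_I$ belong to the singular subspace of $K$, and let $\varphi\in\G^s$. The measure $\<LE^K(\cdot)\xi,\varphi\>$ is singular, and its Fourier transform is square integrable by \eqref{eq_smooth}. It therefore vanishes. Hence $L\xi=0$ and $\xi=pL\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Since $\Sigma$ is closed and countable, Propositions \ref{prop_LAP} and \ref{prop_lift} give assertions 1, 3 and 5. They also show that the spaces $\K_I$ span a dense subspace of $\K_{\rm ac}(K)$.

For assertion 2, observe that $\ker(1+V)\subset\ker H$. The quotient $\HH/\ker(1+V)$, endowed with $Q$, is a Pontryagin space with $\kappa_-\le\kappa$ negative squares, on which $U(t)$ acts unitarily. By Naimark's theorem \cite{Na}, a commuting family of unitary operators in such a space has a common invariant subspace of dimension $\kappa_-$ on which $Q\le0$. This subspace is maximal non-positive, so $Q\ge0$ on its $Q$-orthogonal complement. The preimage of this complement in $\HH$ is admissible and has codimension $\kappa_-$.

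We turn to assertion 4, for $t\to+\infty$; the other sign is identical. By Duhamel's formula, $e^{-irH_0}-pU(r)$ is compact for each $r\in\R$, and its restriction to $\K$ is bounded uniformly in $r$. Fourier inversion and dominated convergence then show that, for $f\in C_c^\infty(\R)$,
\begin{equation}\label{eq_cutoff}
f(H_0)\xi_t-f(K)\xi_t\to0\quad\text{whenever }\xi_t\in\K\text{ is bounded and tends weakly to }0 .
\end{equation}

Take $I$, $I'$ and $L$ as in the previous proof. For $\xi\in\K_I$ and $\eta\in E^{H_0}(I')\HH$, set $\omega(t):=Le^{-itK}\xi$ and $\eta(t):=e^{-itH_0}\eta$. Since $HL=LK$, the derivative of $\<\omega(t),\eta(t)\>$ is $-i\<V\omega(t),H_0\eta(t)\>$. As $V\in\B(\G^{-s},\G^s)$, we get
\begin{equation}\label{eq_Cauchy}
\big|\<\omega(t_2),\eta(t_2)\>-\<\omega(t_1),\eta(t_1)\>\big|
\le C\|\omega\|_{L^2(t_1,t_2;\G^{-s})}\|H_0\eta\|_{L^2(t_1,t_2;\G^{-s})} .
\end{equation}
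The last factor is at most $C\|\eta\|$ by \eqref{eq_Kato}. Taking the supremum over $\|\eta\|\le1$ and using \eqref{eq_smooth}, we see that $E^{H_0}(I')e^{itH_0}\omega(t)$ converges.

Now $e^{-itK}\xi$ tends weakly to $0$ and $L-1$ has finite rank, so $\omega(t)-e^{-itK}\xi\to0$. Moreover $E^{H_0}(\R\setminus I')e^{-itK}\xi\to0$, by \eqref{eq_cutoff} with $f$ equal to $1$ on $I$ and supported in $I'$. Thus $W_+\xi$ exists for $\xi\in\K_I$, and by density for all $\xi\in\K_{\rm ac}(K)$. Since $V$ is compact,
$$
\|W_+\xi\|^2=\lim_{t\to\infty}\big(Q(\xi)-\<Ve^{-itK}\xi,e^{-itK}\xi\>\big)=Q(\xi).
$$
The isometry $W_+$ intertwines the two unitary groups. Its range is therefore a closed subspace of $\HH_{\rm ac}(H_0)$ which reduces $H_0$.

Suppose finally that $\X\cap\HH_1$ has finite codimension in $\HH_1$, and that $W_+$ is not onto. Then there are a compact interval $I\subset\R\setminus\Sigma$, a function $f\in C_c^\infty(\R)$ supported in $I$, and a vector $\eta\ne0$ in $\HH_{\rm ac}(H_0)$ such that $\eta\perp\Ran W_+$ and $f(H_0)\eta=\eta$. Let $P_\K$ be the orthogonal projection of $\HH$ onto $\K$. The operator $(1-P_\K)P$ has finite rank, and $\eta(t)\in\HH_1$ tends weakly to $0$. Hence $P_\K\eta(t)-\eta(t)\to0$. By \eqref{eq_cutoff}, the vectors $\zeta_t:=f(K)P_\K\eta(t)\in\K_I$ satisfy $\zeta_t-\eta(t)\to0$, and thus $L\zeta_t-\eta(t)\to0$.

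We apply \eqref{eq_Cauchy} on $(t,\infty)$ with $\xi=e^{itK}\zeta_t$. Since $\<W_+\xi,\eta\>=0$, we obtain with \eqref{eq_smooth}
$$
|\<L\zeta_t,\eta(t)\>|\le C\|\zeta_t\|\,\|H_0\eta\|_{L^2(t,\infty;\G^{-s})}\to0 .
$$
The left-hand side tends to $\|\eta\|^2$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_twist}]
Since $q$ is constant, we use the scalar product of $L^2(M)$. We claim that there is $C_0=C_0(M,\psi)$ such that
\begin{equation}\label{eq_uniform}
\|B(z)\|_{\B(\V,\V^*)}+\|PR_0(z)\|_{\B(\V,\V^*)}\le C_0\qquad\forall z\in\C\setminus\R .
\end{equation}
Both operators vanish on the mode $n=0$. On the other modes they differ by the factor $(n\Omega)^{-1}$.

In each cell we use a smooth partition of unity $\sum\chi(h)^2=1$, with one term supported close to each regular end and one term vanishing near these ends. The contribution of the latter term is bounded by Lemma \ref{lem_scalar} and by Proposition \ref{prop_Gamma} with $r=3/4$ and $k\in\{0,1/2\}$.

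Near a regular end $h_*$, we use the variable $y:=\log|\Omega(h)-\Omega(h_*)|$. By assumption, $e^y$ is comparable to $d:=|h-h_*|$. The contribution of this end to $\<B(z)\varphi,\varphi'\>$ is
$$
\sum_{n\ne0}\int\frac{\chi^2\varphi_n\overline{\varphi'_n}}{\Omega-z/n}\,\d h
=\pm\sum_{n\ne0}\int\frac{e^y}{e^y-c_n}\,\frac{\chi^2}{|\Omega'|}\,\varphi_n\overline{\varphi'_n}\,\d y,
\qquad c_n:=\pm\big(z/n-\Omega(h_*)\big).
$$
The functions $\chi$, $1/|\Omega'|$ and $1/\Omega$ are bounded, and so are their derivatives in $y$. By Lemma \ref{lem_scalar} with $r=1$, it is enough to check that
\begin{equation}\label{eq_end}
\sum_{n\ne0}\int_{\operatorname{supp}\chi}\big(|\varphi_n|^2+d^2|\partial_h\varphi_n|^2\big)\frac{\d h}{d}\le C\|\nabla\varphi\|_{L^2}^2\qquad\forall\varphi\in\V .
\end{equation}
At a centre, $|\nabla\psi|$ is comparable to $d^{1/2}$, and \eqref{eq_dX} gives $|\partial_\theta X|+d|\partial_hX|\le Cd^{1/2}$. Since $|\varphi_n|\le|n\varphi_n|$, the chain rule yields \eqref{eq_end}. At a boundary component, $X$ is a diffeomorphism up to $h_*$, and $\varphi_n(h_*)=0$ for $n\neq0$. Hence $|\varphi_n(h)|^2\le d\int|\partial_h\varphi_n|^2\d h$, and \eqref{eq_end} follows again. This proves \eqref{eq_uniform}.

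Let $0<q<1/C_0$. Then $Q$ is positive definite, and $U(t)$ is uniformly bounded. The map $G$ is isometric from $\V^*$ to $\V$, so \eqref{eq_factor} and \eqref{eq_uniform} give
$$
\|(H-z)^{-1}\omega\|_{\V^*}\le(1-qC_0)^{-1}\|R_0(z)\omega\|_{\V^*}.
$$
We apply Kato's theorem with $I=\R$ and $j=P:\HH\to\V^*$. For $\omega\in\HH_1$, it shows that the $L^2$ norm of the right-hand side on any line $\im z=\epsilon\ne0$ is at most $C\|\omega\|$. Plancherel's theorem then gives \eqref{eq_global}.

An eigenvector for a non-zero eigenvalue would belong to $\HH_1$. By \eqref{eq_global} its velocity would vanish, so it would be constant. Since constants are orthogonal to $\HH_1$, no such eigenvector exists.
\end{proof}

It remains to verify the three examples of Section \ref{sec_intro}.

\begin{proof}[Proof of Example \ref{ex_cell}]
By reflection, vorticities in the square correspond to functions on $\R^2/(2\pi\Z)^2$ which are odd in each variable, and this class is invariant under $U(t)$. On the torus, $\psi$ is an analytic Morse function and $q=-2$. Along an orbit one has $\dot x^2=\sin^2x-h^2$, which gives
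$$
\Pi(h)=4\int_0^{\pi/2}\big(1-(1-h^2)\sin^2\vartheta\big)^{-1/2}\d\vartheta .
$$
Thus $\Pi'\ne0$ and $\Pi(\pm1)=2\pi$, so that $\CC=\{1\}$ and $\tau=\Z$.

The function $\psi$ belongs to $\ker H$ and to $\ker H_0$. The odd functions orthogonal to $\psi$ therefore form an invariant subspace $\X$. The second Dirichlet eigenvalue of the square is $5$, so $Q(\omega)\ge(\frac12-\frac15)\|\omega\|_{L^2}^2$ on $\X$. Theorem \ref{thm_main} applies with $\N=\{0\}$, and the component of $\omega$ along $\psi$ is stationary.
\end{proof}

\begin{proof}[Proof of Example \ref{ex_Arnold}]
By analytic elliptic regularity, $\psi$ is analytic up to the boundary, and $\tau$ is discrete. If $F'>0$, then $V\ge0$. If $-\mu_1<F'<0$, then $Q(\omega)\ge\int_M(|q|^{-1}-\mu_1^{-1})|\omega|^2$. In both cases $Q$ is positive definite, and Theorem \ref{thm_main} applies with $\X=\HH$.
\end{proof}

\begin{proof}[Proof of Example \ref{ex_eye}]
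The rescaled function $\delta^{-1}\psi(x,\sqrt\delta\,Y)$ is analytic in $(x,Y,\delta,\varepsilon)$, and equals the pendulum Hamiltonian $Y^2/2+\cos x$ at $\delta=0$. Below the level $2$, the pendulum has one centre, one saddle and three cells. Its periods are
$$
4\int_0^{\pi/2}\frac{\d\vartheta}{\sqrt{1-\frac{1+h}2\sin^2\vartheta}}\quad(-1\le h<1),\qquad
\int_0^{2\pi}\frac{\d x}{\sqrt{2(h-\cos x)}}\quad(1<h\le2),
$$
and their derivatives vanish nowhere.

For small parameters the phase portrait is unchanged. Away from the saddle level, the periods are jointly analytic in $h$ and the parameters, up to the regular ends. The same is true of $\alpha$ and $\beta$ in \eqref{eq_period}. To see this, choose analytic Morse coordinates depending on the parameters, in which $|h-h_*|=ab$ and the area element is $\sum\mu_{ij}a^ib^j\,\d a\,\d b$. With $d=|h-h_*|$, the passage time through a small box $0<a,b\le r$ is
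$$
\sum_i\mu_{ii}d^i\log(r^2/d)+\sum_{i\ne j}\mu_{ij}\frac{d^jr^{i-j}-d^ir^{j-i}}{i-j},
$$
which has the required form.

Fix $\delta>0$ small. It follows that the assumptions of Theorem \ref{thm_twist} on $\psi$ hold for all small $\varepsilon\ge0$. The bounds on $\psi$, $\Pi$, $1/\Pi'$ and $\Pi''$ used in its proof, as well as the Sobolev constants of $M$, are uniform in $\varepsilon$. Hence $C_0$ stays bounded as $\varepsilon\to0$. Since $q=\varepsilon$, the operator $H$ has no non-zero eigenvalue for small $\varepsilon>0$. Theorem \ref{thm_main} with $\X=\HH$ then gives \eqref{eq_resolution}, with the sum reduced to a single stationary term.
\end{proof}

\end{document}
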